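\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\dfn}[1]{\textbf{#1}}
\newcommand{\T}{\mathcal T}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{How hard it is to recognize a triangulation of $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that recognizing the $4$--sphere is $\coNP$--hard. From a Boolean
formula we construct, in polynomial time, a triangulated homology $4$--sphere.
It is PL homeomorphic to $S^4$ if the formula is unsatisfiable, and it is not
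simply connected otherwise. Thus, unless $\NP=\coNP$, there is no system of
short certificates for $S^4$, in contrast to $S^3$.

The same lower bound holds for the recognition of any fixed closed
$4$--manifold, for triviality and Andrews--Curtis triviality of balanced
presentations, for contractibility of $2$--complexes, and for unknottedness of
$2$--spheres in $S^4$. We also show that recognizing $S^2\times S^2$ is
$\PSPACE$--hard.
\end{abstract}

\subjclass[2020]{Primary 57Q15, 68Q17; Secondary 57K40, 57K45, 20F10}
\keywords{Recognition of the $4$--sphere, balanced presentation,
Andrews--Curtis move, $2$--knot, computational complexity}

\maketitle

\section{Introduction}

\subsection{Method and results}

To \dfn{recognize} a closed PL manifold $W$ means to decide whether a given
triangulation is PL homeomorphic to $W$. For spheres this is also a question
about convexity, because a triangulation is a PL sphere if and only if
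stellar subdivisions turn it into the boundary complex of a convex
polytope~\cite{AI}.

In dimension three, King~\cite{King} showed that fewer than $2^{401n^2}$ local
subdivisions make any triangulation of $S^3$ with $n$ tetrahedra polytopal. He
also obtained a recognition algorithm for $S^3$ that tries all sequences of
local moves up to an explicit length. The first algorithm had been given by
Rubinstein and Thompson~\cite{Thompson}. Recognition of $S^3$ is now known to
lie in $\NP$, by Ivanov~\cite{Ivanov} and Schleimer~\cite{Schleimer}. By
Zentner~\cite{Zentner} it lies in $\coNP$ under the generalized Riemann
hypothesis; see~\cite{BS} on the removal of that hypothesis. For $d\ge5$, a
theorem of Novikov says that no algorithm recognizes $S^d$; see~\cite{VKF}.

This paper deals with the remaining dimension. Whether $S^4$ can be recognized
is a long-standing open problem, and the known lower bounds are of two kinds.
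The first kind concerns larger manifolds. Markov~\cite{Markov} proved that
$\#_k(S^2\times S^2)$ is unrecognizable for some $k$, and Tancer~\cite{Tancer}
showed that $k=9$ suffices. Recently Burke~\cite{Burke} proved
$\PSPACE$--hardness for $k=2$. The second kind concerns particular methods. By
Lishak and Nabutovsky~\cite{LN}, the number of bistellar moves needed to
simplify a triangulation of $S^4$ exceeds every tower of exponentials of fixed
height; see also Bridson~\cite{Bridson} and Lishak~\cite{Lishak}. This rules
out a direct analogue of King's bounds, but says nothing about other algorithms
or other certificates. To our knowledge, no hardness result for $S^4$ itself
was known. Our main result gives one.

\begin{theorem}\label{thm:sphere}
There is a polynomial time algorithm that associates to any Boolean formula
$\varphi$ in $3$--conjunctive normal form a triangulated PL homology
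$4$--sphere $\T_\varphi$ with the following properties.
\begin{enumerate}
\item If $\varphi$ is unsatisfiable, then $\T_\varphi$ is PL homeomorphic to
$S^4$.
\item If $\varphi$ is satisfiable, then $\pi_1(\T_\varphi)$ is infinite.
\end{enumerate}
In particular, recognizing $S^4$ is $\coNP$--hard.
\end{theorem}

All hardness statements refer to polynomial time many-one reductions.
Theorem~\ref{thm:sphere} applies equally to recognition up to PL
homeomorphism, homeomorphism or homotopy equivalence, and it does not depend on
the smooth Poincar\'e conjecture. It implies that $S^4$ cannot be recognized in
polynomial time unless $\mathsf P=\NP$, and that recognition is not in $\NP$
unless $\NP=\coNP$. It also shows that it is $\coNP$--hard to decide whether a
triangulated $4$--manifold can be made polytopal by subdivisions at all. We do
not settle whether $S^4$ is recognizable.

Theorem~\ref{thm:sphere} comes from a statement about groups. A presentation is
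\dfn{balanced} if it has as many relators as generators. An
\dfn{Andrews--Curtis move} replaces a relator by its inverse, by a conjugate,
or by its product with another relator. We call a presentation
\dfn{AC--trivial} if such moves turn its list of relators into the list of its
generators, possibly followed by empty words.

\begin{theorem}\label{thm:groups}
There is a polynomial time algorithm that associates to any formula $\varphi$
in $3$--conjunctive normal form a balanced presentation $\Qq_\varphi$ of a
perfect group. If $\varphi$ is unsatisfiable, then $\Qq_\varphi$ is
AC--trivial. If $\varphi$ is satisfiable, then the group is infinite.
\end{theorem}

The two theorems give lower bounds for several related problems.

\begin{corollary}\label{cor:list}
Each of the following problems is $\coNP$--hard.
\begin{enumerate}
\item Recognize $W$, for any fixed closed connected PL $4$--manifold $W$.
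\item Decide whether a balanced presentation defines the trivial group.
\item Decide whether a balanced presentation is AC--trivial.
\item Decide whether a $2$--dimensional simplicial complex is contractible.
\item Decide whether a $5$--dimensional simplicial complex is a manifold,
in either the PL or the topological sense.
\end{enumerate}
\end{corollary}

The situation for knots resembles that for spheres. Unknottedness of a
$d$--sphere in $S^{d+2}$ is decidable for $d=1$ by Haken, and undecidable for
$d\ge3$ by Nabutovsky and Weinberger~\cite{NW}. For $d=2$ we obtain the
following.

\begin{theorem}\label{thm:knots}
Given a triangulation that is PL homeomorphic to $S^4$ and a subcomplex that is
a locally flat $2$--sphere, it is $\coNP$--hard to decide whether the
$2$--sphere is unknotted.
\end{theorem}

If we allow one more relator, the method gives a stronger bound. It lowers the
number of summands in Burke's theorem from two to one.

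\begin{theorem}\label{thm:pspace}
Recognizing $S^2\times S^2$ is $\PSPACE$--hard.
\end{theorem}

\subsection{Outline and organization of the proofs}

Write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. For integers $M\ge1$ and $X$,
consider the balanced presentation
\begin{equation}\label{eq:main}
\bigl\langle\, t,a,c,b \bigm| a^t=a^2,\quad c^{\,a^M}=c^2,\quad b^w=b^2,\quad
t^b=t^2\,\bigr\rangle,\qquad w=\bigl[c,\,c^{\,a^X}\bigr].
\end{equation}
If $M$ divides $X$, then the first two relations imply $w=1$. The generators
$b$, $t$, $a$, $c$ then die one after the other, and each step consists of
Andrews--Curtis moves. If $M$ does not divide $X$, then the group is an
amalgamated product, and it is infinite.

The relation $a^t=a^2$ provides short descriptions of certain powers of $a$
whose exponents have exponentially many digits. We show that divisibility among
these exponents can express unsatisfiability. The manifold $\T_\varphi$ is the
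boundary of a regular neighborhood of the presentation complex in $S^5$.

Several ingredients are due to others. The last two relations
in~\eqref{eq:main} are modeled on Higman's group~\cite{Higman}.
Bridson~\cite{Bridson} and Lishak~\cite{Lishak} used constructions of this kind
to turn a word in a group of deficiency one into a balanced presentation. Their
examples derive from the Baumslag--Gersten group, whose Dehn function is huge
but whose word problem is solvable in polynomial time~\cite{MUW}. The encoding
of truth assignments by roots of unity is due to Plaisted~\cite{Plaisted}. A
connection between divisibility of compressed integers and the conjugacy
problem in the Baumslag--Gersten group was found by Diekert, Myasnikov and
Wei\ss~\cite{DMW}. The new step is to place the divisor $M$ in a relation. This
makes the word problem hard without increasing the number of relators over the
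number of generators, as a homology sphere requires in this construction.

For Theorem~\ref{thm:pspace} we use the compressed word problem of Thompson's
group $F$~\cite{BFLW}. (Compressed word problems also enter in~\cite{Burke}.)
We obtain one of the two defining relations of $F$ from the center of the
trefoil group, and this saves a summand.

Subsection~\ref{sec:tele} describes the passage from a word to a presentation,
and Subsection~\ref{sec:div} contains the arithmetic.
Theorem~\ref{thm:groups} is proved in Subsection~\ref{sec:groups}.
In Subsection~\ref{sec:thick} we pass to triangulations and prove
Theorem~\ref{thm:sphere} and Corollary~\ref{cor:list}.
Theorems~\ref{thm:knots} and~\ref{thm:pspace} are proved in
Subsections~\ref{sec:knots} and~\ref{sec:pspace}.

\section{Balanced presentations}

\subsection{Telescopic presentations}\label{sec:tele}

We recall three standard facts.

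First, suppose that a relator $r$ and a word $r'$ are equal in the group
presented by the remaining relators. Then $r'$ is the product of $r$ with
conjugates of those relators and their inverses. So $r$ can be replaced by $r'$
by Andrews--Curtis moves. We call this a \dfn{substitution}.

Second, we need the normal form theorem for an amalgamated product $H*_CL$;
see~\cite[Chapter IV]{LS}. The factors embed, and
\begin{equation}\label{eq:nf}
h_0\,l_1\,h_1\cdots l_r\,h_r\ne1
\end{equation}
whenever $r\ge1$, all $l_i$ lie in $L\setminus C$, all $h_i$ lie in $H$, and
$h_1,\dots,h_{r-1}\notin C$. In particular, if $h\in H$ and $l\in L$ have no
non-zero power in $C$, then they are a basis of a free group of rank two.

Third, let
\[
\Lambda(u,v)=\langle\,u,v\mid v^u=v^2\,\rangle\cong\Z[\tfrac12]\rtimes\Z .
\]
In this group $u$ and $v$ have infinite order, $\langle u\rangle\cap\langle
v\rangle=1$, and all conjugates of $v$ commute with each other.

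\begin{definition}
A presentation $\Pp$ is \dfn{telescopic}, with \dfn{root} $t$ and
\dfn{surplus} $e\ge0$, if its generators can be listed as $t=g_0,g_1,\dots,g_n$
and its relators as $r_1,\dots,r_n,s_1,\dots,s_e$ so that the following holds
for $i=1,\dots,n$. The relator $r_i$ involves only $g_0,\dots,g_i$, and it
reduces to $g_i^{\pm1}$ when $g_0,\dots,g_{i-1}$ are erased.
\end{definition}

To \dfn{abbreviate} a word $u$ means to append a new generator $g$ and the
relator $g^{-1}u$. This does not change the group. It turns a telescopic
presentation into a telescopic presentation with the same root and surplus.

\begin{construction}\label{con:close}
Let $\Pp$ be telescopic with root $t$, and let $w$ be a word in its generators.
We obtain $\Pp[w]$ by adding one generator $b$ and the two relators
\[
b^w\,b^{-2},\qquad t^b\,t^{-2}.
\]
The number of relators of $\Pp[w]$ exceeds the number of its generators by the
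surplus of $\Pp$.\qed
\end{construction}

\begin{lemma}\label{lem:close}
Let $B$ be the group presented by $\Pp$, and let $G$ be the group presented by
$\Pp[w]$.
\begin{enumerate}
\item The group $G$ is perfect.
\item If $w=1$ in $B$, then $\Pp[w]$ is AC--trivial.
\item If $w$ and $t$ are a basis of a free subgroup of rank two in $B$, then
$B$ embeds in $G$. In particular, $G$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
In the abelianization, the two new relators give $b=t=0$. The relators
$r_1,\dots,r_n$ then give $g_1=\dots=g_n=0$, in this order. This proves (1).

Suppose that $w=1$ in $B$. Using the relators of $\Pp$, we substitute $b^{-1}$
for $b^wb^{-2}$. Using the relator $b^{-1}$, we substitute $t^{-1}$ for
$t^bt^{-2}$. For $i=1,\dots,n$ in turn, the generators $g_0,\dots,g_{i-1}$ now
occur as relators up to inversion, so we can substitute $g_i^{\pm1}$ for $r_i$.
Finally we substitute the empty word for each $s_j$. This proves (2).

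For (3), let $E=\Lambda(\omega,b)*_{\langle b\rangle}\Lambda(b,\tau)$. No
non-zero power of $\omega$ or $\tau$ lies in $\langle b\rangle$. So $\omega$
and $\tau$ are a basis of a free subgroup of $E$. The group $G$ is the
amalgamated product of $B$ and $E$ along the isomorphism $w\mapsto\omega$,
$t\mapsto\tau$ of free subgroups. Hence $B$ embeds in $G$.
\end{proof}

\subsection{Unsatisfiability as divisibility}\label{sec:div}

Let $\varphi$ be a formula with variables $1,\dots,n$ and clauses
$C_1,\dots,C_m$, each with at most three literals. Let $p_1<\dots<p_n$ be the
first $n$ primes, and let $N=p_1\cdots p_n$. We define integer polynomials
\[
u_i(x)=\sum_{k=0}^{p_i-1}x^{kN/p_i},\qquad
f_j=\sum_{i\in C_j}u_i+\sum_{\neg i\in C_j}(p_i-u_i),\qquad
f=f_1\cdots f_m .
\]
The following lemma is a variant of Plaisted's reduction~\cite{Plaisted}.

\begin{lemma}\label{lem:roots}
The polynomial $x^N-1$ divides $f$ if and only if $\varphi$ is unsatisfiable.
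\end{lemma}

\begin{proof}
To an $N$--th root of unity $\zeta$ we associate the assignment in which the
variable $i$ is true if and only if $\zeta^{N/p_i}=1$. Every assignment arises
in this way: take $\zeta$ whose order is the product of the primes $p_i$ with
$i$ false.

We have $u_i(\zeta)=p_i$ if $i$ is true, and $u_i(\zeta)=0$ if $i$ is false.
Hence $f_j(\zeta)$ is a sum of non-negative integers, and it vanishes exactly
when all literals of $C_j$ are false. So $f(\zeta)=0$ exactly when the
assignment of $\zeta$ does not satisfy $\varphi$. The lemma follows, since
$x^N-1$ has simple roots.
\end{proof}

Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients of a
polynomial. Then $\|f_j\|\le6p_n$ and $\|f\|\le(6p_n)^m$. Let $K$ be the least
integer with $2^{K-1}>(6p_n)^m$. We put
\begin{equation}\label{eq:MX}
M=2^{KN}-1,\qquad X=f(2^K).
\end{equation}

\begin{lemma}\label{lem:integers}
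The integer $M$ divides $X$ if and only if $\varphi$ is unsatisfiable.
\end{lemma}

\begin{proof}
Let $R$ be the remainder of $f$ modulo $x^N-1$. It is obtained by reducing all
exponents modulo $N$, so $\|R\|\le\|f\|<2^{K-1}$. We have $X\equiv R(2^K)$
modulo $M$, and
\[
|R(2^K)|\le\|R\|\,2^{K(N-1)}<2^{KN-1}\le M .
\]
Thus $M$ divides $X$ if and only if $R(2^K)=0$. If $R\ne0$ and $R(2^K)=0$, then
the lowest non-zero coefficient of $R$ is divisible by $2^K$. This contradicts
$\|R\|<2^{K-1}$. So $M$ divides $X$ if and only if $R=0$, and
Lemma~\ref{lem:roots} applies.
\end{proof}

The integers $M$ and $X$ are too long to be written down in polynomial time.
The corresponding powers of $a$ in $\Lambda(t,a)$ nevertheless have short
descriptions.

\begin{lemma}\label{lem:short}
From $\varphi$ one can compute in polynomial time a telescopic presentation of
$\Lambda(t,a)$, with root $t$ and surplus $0$, that has generators $\mu$ and
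$g$ representing $a^M$ and $a^X$.
\end{lemma}

\begin{proof}
The presentation $\langle t,a\mid a^ta^{-2}\rangle$ is telescopic with root $t$
and surplus $0$. We only add abbreviations to it. The numbers $p_n$, $K$ and
$\log N$ are bounded by polynomials in $n$ and $m$. By repeated squaring we
introduce generators for $t^{2^k}$, for all $k\le\log_2(KN)$. Then every power
$t^E$ with $0\le E\le KN$ is represented by a word of length $O(\log(KN))$,
which is read off from the binary expansion of $E$.

For any integer $J$ we have $(a^J)^{t^E}=a^{2^EJ}$. Let $\mu$ abbreviate
$a^{t^{KN}}a^{-1}$, which equals $a^M$. Write $f_j=\sum_k\gamma_{j,k}\,x^k$.
All exponents $k$ are less than $N$, and $\sum_k|\gamma_{j,k}|\le6p_n$. Put
$a_0=a$. For $j=1,\dots,m$, let $a_j$ abbreviate the word
\[
\prod_{k:\ \gamma_{j,k}\ne0}\bigl(a_{j-1}^{\,\gamma_{j,k}}\bigr)^{t^{Kk}} .
\]
This word has length $O(p_n\log(KN))$. If $a_{j-1}=a^J$, then
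$a_j=a^{Jf_j(2^K)}$. By induction, $g=a_m$ represents $a^X$.
\end{proof}

\subsection{A word that tests divisibility}\label{sec:groups}

\begin{construction}\label{con:seed}
To the presentation of Lemma~\ref{lem:short} we append a generator $c$ and the
relator $c^\mu c^{-2}$. The result $\Pp_\varphi$ is telescopic, with root $t$
and surplus $0$. Since $\mu=a^M$ has infinite order, it presents the
amalgamated product
\[
B_\varphi=\Lambda(t,a)*_{\langle\mu\rangle}\Lambda(\mu,c).
\]
We define
\[
w_\varphi=[c,c^g]=c^{-1}\,g^{-1}\,c^{-1}\,g\,c\,g^{-1}\,c\,g ,
\qquad \Qq_\varphi=\Pp_\varphi[w_\varphi].
\]
Up to abbreviations, $\Qq_\varphi$ is the presentation~\eqref{eq:main}.\qed
\end{construction}

\begin{lemma}\label{lem:test}
If $\varphi$ is unsatisfiable, then $w_\varphi=1$ in $B_\varphi$. If $\varphi$
is satisfiable, then $w_\varphi$ and $t$ are a basis of a free subgroup of rank
two in $B_\varphi$.
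\end{lemma}

\begin{proof}
Write $w=w_\varphi$. If $\varphi$ is unsatisfiable, then $g=\mu^{X/M}$ by
Lemma~\ref{lem:integers}. So $c^g$ is a conjugate of $c$ in $\Lambda(\mu,c)$,
and it commutes with $c$.

Let $\varphi$ be satisfiable. Then $M$ does not divide $X$, so
$g^{\pm1}\notin\langle\mu\rangle$. The element $t$ has infinite order. It
remains to show that
\[
t^{j_0}\,w^{k_1}\,t^{j_1}\cdots w^{k_r}\,t^{j_r}\ne1
\]
if $r\ge1$ and $k_1,\dots,k_r,j_1,\dots,j_{r-1}$ are non-zero.

We expand the powers of $w$. The result is a product of letters $c^{\pm1}$,
which lie in $\Lambda(\mu,c)\setminus\langle\mu\rangle$, and of elements of
$\Lambda(t,a)$. Within one power of $w$, any two consecutive letters $c^{\pm1}$
are separated by $g$ or $g^{-1}$. The last letter $c^{\pm1}$ of $w^{k_i}$ and
the first letter $c^{\pm1}$ of $w^{k_{i+1}}$ are separated by
\[
g^{\varepsilon}\,t^{j_i}\,g^{-\delta},\qquad \varepsilon,\delta\in\{0,1\}.
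\]
The homomorphism $\Lambda(t,a)\to\Z$ with $t\mapsto1$ and $a\mapsto0$ sends
this element to $j_i\ne0$. So it does not lie in $\langle\mu\rangle$ either.
By~\eqref{eq:nf}, the product is non-trivial.
\end{proof}

\medskip\noindent
\emph{Proof of Theorem~\ref{thm:groups}.}
The presentation $\Qq_\varphi$ is balanced, because $\Pp_\varphi$ has surplus
$0$. It is computable in polynomial time by Lemma~\ref{lem:short}. The
remaining claims follow from Lemmas~\ref{lem:close} and~\ref{lem:test}.\qed

\section{Triangulations}

\subsection{Thickening a presentation}\label{sec:thick}

The \dfn{length} of a presentation is the number of generators and relators
plus the total length of the relators. For regular neighborhoods and handles we
refer to~\cite{RS}.

\begin{construction}\label{con:thick}
Let $\Qq$ be a presentation of length $\ell$. Its presentation complex has one
vertex, a loop for each generator, and a disc for each relator. We divide each
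loop into three edges. We triangulate each disc by a collar, with one new
vertex for each boundary edge, and a cone over the inner boundary of the
collar. This gives a simplicial complex $Y(\Qq)$ with $v=O(\ell)$ vertices.

Any three vertices of a cyclic $6$--polytope span a face; see~\cite{Ziegler}.
So $Y(\Qq)$ is a subcomplex of the boundary of the cyclic $6$--polytope with
$\max\{v,7\}$ vertices. This boundary is a PL $5$--sphere with $O(\ell^3)$
facets, which are listed by Gale's evenness condition.

Let $U(\Qq)$ be the simplicial neighborhood of $Y(\Qq)$ in the second
barycentric subdivision of this sphere. It is a regular neighborhood. Its
boundary $\T(\Qq)=\partial U(\Qq)$ is a triangulated closed PL $4$--manifold
with $O(\ell^3)$ simplices, computable from $\Qq$ in polynomial time.\qed
\end{construction}

The next lemma is essentially due to Andrews and Curtis~\cite{AC}. We include
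the argument, since we also need it for presentations that are not balanced.

\begin{lemma}\label{lem:thick}
Let $Y\subset S^5$ be a PL embedded presentation complex of a presentation
$\Qq$, and let $U$ be a regular neighborhood of $Y$.
\begin{enumerate}
\item The manifold $\partial U$ is connected, and $\pi_1(\partial U)$ is the
group presented by $\Qq$.
\item If $\Qq$ is balanced and presents a perfect group, then $Y$ is acyclic
and $\partial U$ is a homology $4$--sphere.
\item Suppose that Andrews--Curtis moves turn the relators of $\Qq$ into
distinct generators and $e$ empty words, and that $d$ generators do not occur
among them. Then $U$ is PL homeomorphic to the boundary connected sum of a
$5$--ball, $d$ copies of $S^1\times B^4$, and $e$ copies of $S^2\times B^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement $U\setminus Y$ deformation retracts to $\partial U$. Since $Y$
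has codimension at least three, general position shows that $U\setminus Y$ is
connected and has the same fundamental group as $U$. This proves (1).

In the situation of (2), the cellular boundary map from $2$--chains to
$1$--chains of $Y$ is a surjection between free abelian groups of the same
finite rank. So it is bijective, and $Y$ and $U$ are acyclic. By Lefschetz
duality, $\partial U$ is a homology sphere.

For (3), let $U_1$ be a regular neighborhood of the wedge of loops in $Y$. It
is an orientable $5$--dimensional handlebody with one $1$--handle for each
generator. The group $\pi_1(\partial U_1)=\pi_1(U_1)$ is free on the
generators. We obtain $U$ from $U_1$ by attaching one $2$--handle for each
relator, along a circle that represents the relator up to conjugacy.

Inverting or conjugating a relator changes only the orientation or the base
path of its attaching circle. Multiplying it by another relator is realized by
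a handle slide. Thus we may assume that the attaching circles represent
distinct generators and $e$ trivial elements.

In the $4$--manifold $\partial U_1$, homotopic embeddings of a disjoint union
of circles are isotopic. So we may assume that each circle of the first kind
runs once over its $1$--handle and over no other, and that the circles of the
second kind are standard circles in disjoint balls. Each $2$--handle of the
first kind cancels a $1$--handle, whatever its framing. Each $2$--handle of the
second kind contributes a boundary connected summand that is a $B^3$--bundle
over $S^2$. This bundle embeds in $S^5$, so it is parallelizable and hence
trivial. The $d$ remaining $1$--handles contribute copies of $S^1\times B^4$.
\end{proof}

\medskip\noindent
\emph{Proof of Theorem~\ref{thm:sphere}.}
Let $\T_\varphi=\T(\Qq_\varphi)$. By Theorem~\ref{thm:groups} and
Construction~\ref{con:thick}, it is computable in polynomial time. By
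Lemma~\ref{lem:thick}, it is a homology sphere whose fundamental group is
presented by $\Qq_\varphi$. This group is infinite if $\varphi$ is satisfiable.

If $\varphi$ is unsatisfiable, then $\Qq_\varphi$ is balanced and AC--trivial.
Lemma~\ref{lem:thick}(3) with $d=e=0$ shows that $U(\Qq_\varphi)$ is a PL
$5$--ball. So $\T_\varphi$ is a PL $4$--sphere. The last claim follows because
unsatisfiability of formulas in $3$--conjunctive normal form is
$\coNP$--complete.\qed

\medskip\noindent
\emph{Proof of Corollary~\ref{cor:list}.}
For (1), form a connected sum of $\T_\varphi$ with a fixed triangulation of
$W$. If $\varphi$ is unsatisfiable, the result is PL homeomorphic to $W$.
Otherwise its fundamental group is $\pi_1(W)*\pi_1(\T_\varphi)$, which has
larger rank than $\pi_1(W)$ by Grushko's theorem.

Claims (2) and (3) are immediate from Theorem~\ref{thm:groups}. For (4), the
complex $Y(\Qq_\varphi)$ is acyclic, so it is contractible exactly when it is
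simply connected.

For (5), take the suspension of $\T_\varphi$. If $\varphi$ is unsatisfiable, it
is a PL $5$--sphere. Otherwise the links of the two suspension points are not
simply connected, so it is not a topological manifold.\qed

\subsection{Knotted $2$--spheres}\label{sec:knots}

We modify Construction~\ref{con:close} so that the ambient manifold is always
$S^4$.

\begin{construction}\label{con:knot}
We obtain $\Qq'$ from $\Pp_\varphi$ by adding two generators $b$, $z$ and the
two relators
\[
b^{w_\varphi}\,b^{-2},\qquad t^{[b,z]}\,t^{-2}.
\]
We obtain the balanced presentation $\Qq''$ from $\Qq'$ by adding the relator
$z$.

Choose a triangle $\sigma$ of $Y(\Qq'')$ in the interior of the disc of the
relator $z$. The neighborhood $U(\Qq'')$ is a union of handles, one for each
simplex of $Y(\Qq'')$. Let $\Sigma$ be the belt sphere of the $2$--handle of
$\sigma$. It is the intersection of $\T(\Qq'')$ with the dual cell of $\sigma$
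in the ambient $5$--sphere. Thus $\Sigma$ is a locally flat $2$--sphere and a
subcomplex of $\T(\Qq'')$, and it is computable in polynomial time.\qed
\end{construction}

\medskip\noindent
\emph{Proof of Theorem~\ref{thm:knots}.}
The presentation $\Qq''$ is AC--trivial for every $\varphi$. Indeed, the
relator $z$ allows us to substitute $t^{-1}$ for $t^{[b,z]}t^{-2}$. We then
replace the relators of $\Pp_\varphi$ by generators, as in
Lemma~\ref{lem:close}. Finally we substitute $b^{-1}$ for
$b^{w_\varphi}b^{-2}$. So $\T(\Qq'')$ is a PL $4$--sphere.

Let $U'$ be the union of all handles other than that of $\sigma$. Removing the
interior of $\sigma$ from $Y(\Qq'')$ leaves a complex that collapses to the
presentation complex of $\Qq'$. So $U'$ is a regular neighborhood of the
latter. The exterior of $\Sigma$ is the exterior of the attaching circle
$\gamma\subset\partial U'$ of the last handle, and $\gamma$ represents $z$. By
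general position and Lemma~\ref{lem:thick}(1), the group of the knot $\Sigma$
is presented by $\Qq'$.

Let $\varphi$ be unsatisfiable. As in Lemma~\ref{lem:close}(2),
Andrews--Curtis moves turn the relators of $\Qq'$ into all generators except
$z$. By Lemma~\ref{lem:thick}(3) we have $U'\cong S^1\times B^4$. The circle
$\gamma$ generates $\pi_1(S^1\times S^3)$, so it is isotopic to
$S^1\times\{*\}$. Its meridian $2$--sphere therefore bounds a $3$--ball in the
exterior of $\gamma$. For either framing of $\gamma$, the belt sphere $\Sigma$
is parallel to this meridian. Hence $\Sigma$ bounds a locally flat $3$--ball
and is unknotted.

Let $\varphi$ be satisfiable. In the group
\[
E'=\bigl(\Lambda(\omega,b)*\langle z\rangle\bigr)*_{[b,z]=y}\Lambda(y,\tau),
\]
no non-zero power of $\omega$ or $\tau$ lies in the amalgamated cyclic
subgroup. So $\omega$ and $\tau$ are a basis of a free subgroup. By
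Lemma~\ref{lem:test}, the group of $\Sigma$ is the amalgamated product of
$B_\varphi$ and $E'$ along $w_\varphi\mapsto\omega$, $t\mapsto\tau$. It is not
abelian, so $\Sigma$ is knotted.\qed

\subsection{One summand $S^2\times S^2$}\label{sec:pspace}

Thompson's group $F$ is torsion-free and has the presentation
\[
F=\bigl\langle\,x_0,x_1\bigm|[x_0x_1^{-1},\,x_0^{-1}x_1x_0],\
[x_0x_1^{-1},\,x_0^{-2}x_1x_0^{2}]\,\bigr\rangle;
\]
see~\cite{CFP}. A \dfn{compressed word} is a sequence of abbreviations, each a
word in the generators and the earlier abbreviations. Its value is the value of
the last one. By Bartholdi, Figelius, Lohrey and Wei\ss~\cite{BFLW}, it is
$\PSPACE$--complete to decide whether a compressed word is trivial in $F$.

We pass to the generators $t=x_0x_1^{-1}$ and $x=x_0$, and we let $y$ stand for
the word $x^{-1}t^{-1}x^2$. Then
\[
F=\langle\,t,x\mid[t,y],\ [t,y^x]\,\rangle .
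\]
The images of $t$ and $y$ form a basis of $F/[F,F]\cong\Z^2$. Therefore
$\langle t,y\rangle\cong\Z^2$ and $\langle t,y\rangle\cap[F,F]=1$.

Let $J=\langle\,t,p\mid ptp=tpt\,\rangle$ be the trefoil group. The element
$z=(tp)^3$ is central in $J$. There is a homomorphism $\rho\colon J\to
\mathrm{SL}_2(\Z)$ with
\[
\rho(t)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\rho(p)=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad
\rho(z)=\begin{pmatrix}-1&0\\0&-1\end{pmatrix}.
\]
Together with the exponent sum $J\to\Z$, it shows that $\langle
t,z\rangle\cong\Z^2$. The image of this subgroup consists of upper triangular
matrices, whereas the lower left entry of $\rho(pt^jp^{-1})$ is $-j$. Hence
\begin{equation}\label{eq:cusp}
p\,t^j\,p^{-1}\notin\langle t,z\rangle\qquad\text{for } j\ne0 .
\end{equation}

\begin{construction}\label{con:thompson}
Let $B$ be the amalgamated product of $J$ and $F$ along the isomorphism
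$\langle t,z\rangle\to\langle t,y\rangle$ with $t\mapsto t$ and $z\mapsto y$.
The relator $[t,y]$ follows from the relation of $J$ and from $y=z$. So $B$ has
the presentation
\[
\Pp=\bigl\langle\,t,p,x\bigm|ptp\,(tpt)^{-1},\quad yz^{-1},\quad
[t,y^x]\,\bigr\rangle .
\]
Erasing $t$ reduces the first relator to $p$. Erasing $t$ and $p$ reduces the
second relator to $x$. Thus $\Pp$ is telescopic, with root $t$ and surplus
$1$.\qed
\end{construction}

\begin{lemma}\label{lem:thompson}
Let $u\in[F,F]$ be non-trivial. Then $u^p$ and $t$ are a basis of a free
subgroup of rank two in $B$.
\end{lemma}

\begin{proof}
The element $t$ has infinite order. A reduced word in $u^p$ and $t$ that is not
a power of $t$ has the form
\[
(t^{j_0}p^{-1})\;u^{k_1}\;(p\,t^{j_1}p^{-1})\;u^{k_2}\cdots
(p\,t^{j_{r-1}}p^{-1})\;u^{k_r}\;(p\,t^{j_r}),
\]
where $r\ge1$ and $k_1,\dots,k_r,j_1,\dots,j_{r-1}$ are non-zero. Since $F$ is
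torsion-free, each $u^{k_i}$ is a non-trivial element of $[F,F]$. So it does
not lie in $\langle t,y\rangle$. By~\eqref{eq:cusp} and~\eqref{eq:nf}, the word
is non-trivial in $B$.
\end{proof}

\medskip\noindent
\emph{Proof of Theorem~\ref{thm:pspace}.}
Let a compressed word with value $u\in F$ be given. Its exponent sums in $t$
and $x$ can be computed in polynomial time. If one of them is non-zero, then
$u\ne1$, and we replace $u$ by the non-trivial element $[t,x]$. So we may
assume that $u\in[F,F]$.

Append the abbreviations of the compressed word to the presentation $\Pp$ of
Construction~\ref{con:thompson}. The result $\Pp_u$ is a telescopic
presentation of $B$ with surplus $1$, and one of its generators represents
$u$. Let $\T=\T(\Pp_u[u^p])$. It is computable in polynomial time.

If $u=1$ in $F$, then $\Pp_u[u^p]$ is AC--trivial by Lemma~\ref{lem:close}. It
has one more relator than generators. Lemma~\ref{lem:thick}(3) with $d=0$ and
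$e=1$ shows that $\T$ is PL homeomorphic to $\partial(S^2\times
B^3)=S^2\times S^2$. If $u\ne1$, then $\pi_1(\T)$ is infinite by
Lemmas~\ref{lem:thompson}, \ref{lem:close} and~\ref{lem:thick}. Thus the
compressed word problem of $F$ reduces to the recognition of $S^2\times
S^2$.\qed

\end{document}
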